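\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Counting triply periodic minimal surfaces]{On the number of triply periodic minimal surfaces with a given lattice}
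\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53A10; Secondary: 03C64, 11P21, 14H42.}
\keywords{triply periodic minimal surfaces, counting, o-minimality, theta functions, Green functions}

\begin{document}

\begin{abstract}
For every flat $3$-torus $T$ and every $g\ge3$, we prove that the space of embedded orientable minimal surfaces of genus $g$ and area at most $A$ has $c_gA^3/\Vol(T)^2+o(A^3)$ connected components, where $c_g>0$ depends only on $g$. In genus three we identify the constant and classify the surfaces in all but $o(A^3)$ of the components. The classification rests on a criterion that reads embeddedness off the real zeros of a theta function.
\end{abstract}

\maketitle

\section{Introduction}
A triply periodic minimal surface in $\R^3$ is the lift of a closed minimal surface in a flat torus $T=\R^3/\Lambda$. One would like to know all the embedded ones that a given lattice carries. Meeks \cite{Mee} found a five-parameter family of genus three, and deduced that every $T$ contains infinitely many examples. Traizet \cite{Tra} proved that every $T$ contains examples of each genus $g\ge3$ with arbitrarily large area. Koiso, Piccione and Shoda \cite{KPS} studied the problem locally. They showed that a surface whose Jacobi fields all come from translations persists uniquely when the lattice moves, and that other solutions bifurcate from the H, rPD, tP and tD families. Families of genus three outside that of Meeks have since been constructed by Chen and Weber \cite{CW} and by Chen \cite{Chen}.

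These results produce surfaces, or describe those near a given one. They leave open how many there are in a torus, and what a typical one looks like. We answer the first question asymptotically in every genus, and the second in genus three.

Let $\E_g(T)$ be the space of closed, connected, orientable, embedded minimal surfaces of genus $g$ in $T$, with the smooth topology. Translations move each surface in a continuous family, so we count connected components. The area is constant on each of them. Let $N_g(T,A)$ be the number of components of area at most $A$.

\begin{mainA}
For each $g\ge3$ there is a constant $c_g\in(0,\infty)$ such that, for every flat $3$-torus $T$,
\[N_g(T,A)\sim c_g\,\frac{A^3}{\Vol(T)^2}\qquad\text{as }A\to\infty.\]
\end{mainA}

Thus neither the exponent nor the constant depends on the shape of the lattice, and the exponent does not depend on the genus.

\begin{remark}
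The model for such a statement is Mirzakhani's count of simple closed geodesics \cite{Mir}. Minimal surfaces have been counted by area in negatively curved $3$-manifolds by Calegari, Marques and Neves \cite{CMN}, and minimal Lagrangians in products of surfaces by Lowe, Marques and Neves \cite{LMN}. Those counts are organized by homotopy classes. Here all the surfaces are unstable, and they are all isotopic to one another \cite{Mee,BO}. To our knowledge the order of growth of $N_g(T,A)$ was not known for any $g$ and $T$.
\end{remark}

In genus three we can say which surfaces are being counted. A primitive vector $m$ of the dual lattice, taken up to sign, determines a rational plane $m^\perp$. The plane has a \emph{shape} $\sigma=(\tau,b)$. Here $E_\tau=\C/(\Z+\tau\Z)$ is the conformal type of $m^\perp/(\Lambda\cap m^\perp)$, and $b_1+b_2\tau$ is the offset between consecutive layers of $\Lambda$. The space $\F$ of shapes carries a natural probability measure $\mu$; see Section~\ref{sub:notations}. Let $G$ be the Green function of $E_\tau$, with $-\Delta G=\delta_0-1/\Im\tau$, and put
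\[\Gamma_\sigma(q)=G(q+p)+G(q-p),\qquad p=\tfrac12(b_1+b_2\tau).\]
Let $\nu(\sigma)$ be the number of critical points of $\Gamma_\sigma$ modulo $q\mapsto-q$. We call a surface of genus three a \emph{Meeks surface} if some translation preserves it and exchanges its sides. This is the symmetry of the five-parameter family of \cite{Mee}.

\begin{mainB}
We have
\[c_3=\frac{\pi}{12\,\zeta(3)}\int_\F\nu\,d\mu,\qquad 4<\int_\F\nu\,d\mu\le7.\]
More precisely, let $T$ be any flat $3$-torus. To each plane $\pm m$ in a set of density one there correspond $\nu(\sigma)$ components of $\E_3(T)$, of area $(2+o(1))|m|\Vol(T)$. Each consists of the translates of one surface, and exactly four consist of Meeks surfaces. These account for all but $o(A^3)$ of the components of area at most $A$.
\end{mainB}

So the Meeks surfaces contribute $\pi A^3/(3\zeta(3)\Vol(T)^2)$ to the count, and a positive proportion of the surfaces in every torus lies outside their family.

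The proof of Theorem~B uses an exact description of $\E_3(T)$. For $\Omega$ in the Siegel half-space of degree $d$, let
\[\theta(z,\Omega)=\sum_{n\in\Z^d}\exp(\pi i\,n^t\Omega n+2\pi i\,n\cdot z).\]
An \emph{even shift} adds to $\Omega$ an integral symmetric matrix with even diagonal. It does not change $\theta$.

\begin{mainC}
Let $T=\R^3/L\Z^3$. The oriented surfaces of $\E_3(T)$, up to translation, correspond bijectively to the $3\times3$ matrices $\Omega$ of the Siegel half-space, up to even shifts, such that, with $Y=\Im\Omega$:
\begin{itemize}
\item[(i)] the zeros of $\theta(\cdot,\Omega)$ in $\R^3$ are exactly the points of $\Z^3$;
\item[(ii)] $\Hess\theta(0,\Omega)=\kappa\,Y^{-1}L^tLY^{-1}$ for some $\kappa\in\C\setminus\{0\}$.
\end{itemize}
Reversing the orientation replaces $\Omega$ by $-\overline\Omega$. The area is $\frac12\tr(LY^{-1}L^t)$.
\end{mainC}

\begin{remark}
Condition (ii) is the classical period problem, which Ejiri \cite{Eji} also treats on the Siegel half-space. The point of Theorem~C is that (i) decides embeddedness. The equation $\nabla\Gamma_\sigma=0$ is Traizet's balancing condition for two necks \cite{Tra,CT}, so the existence half of Theorem~B is essentially his. What is new there is uniqueness, completeness and the count. The bounds on $\nu$ are due to Chen, Fu and Lin \cite{CFL}, who extend a theorem of Lin and Wang \cite{LW}.
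\end{remark}

Let us outline the proof of Theorem~A. A surface of large area is a stack of tori, nearly parallel to a rational plane and joined by small necks. In high genus the necks may cluster at many scales and their balancing equations may degenerate, so we do not try to classify them. We prove instead that the periods of the surface have \emph{bounded integer coordinates}, in a basis of $\Lambda$ adapted to the plane and a basis of homology adapted to the conformal structure (Proposition~\ref{prop:estimates}). This holds uniformly in the shape of the plane.

The period problem is thereby reduced to finitely many systems of equations, all definable in an o-minimal structure. The number of components attached to a plane is then bounded, and for almost every shape it stabilizes as $|m|\to\infty$. Since shapes equidistribute, the theorem follows. The definability of periods goes back to \cite{PS,BKT}; we need only an elementary case. Traizet's construction is used only to show that $c_g\ne0$.

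\section{The definable setup}
\subsection{Notations and terminology}\label{sub:notations}
By scaling, we assume that tori have volume one. For $L\in\mathrm{SL}_3(\R)$ with columns $v_1,v_2,v_3$, put
\[\Lambda=L\Z^3,\qquad T_L=\R^3/\Lambda,\qquad m=m(L)=v_1\times v_2.\]
Then $m$ is a primitive dual vector, and $|m|$ is the area of $m^\perp/(\Z v_1+\Z v_2)$. We call $m^\perp$ horizontal, orient it by $m$, and identify it with $\C$. The \emph{shape} $\sigma(L)=(\tau,b)$ is defined by
\[\tau=v_2/v_1,\qquad v_3=b_1v_1+b_2v_2+m/|m|^2.\]
The pair $(\sigma,|m|)$ determines $L$ up to a rotation. We call $L$ \emph{reduced} if its shape lies in
\[\F=\{|\Re\tau|\le\tfrac12,\ |\tau|\ge1\}\times[0,1]^2,\qquad d\mu=\frac3\pi\,\frac{d\Re\tau\,d\Im\tau}{(\Im\tau)^2}\,db.\]
Every primitive $m$ comes from a reduced basis. If the shape is interior to $\F$, the plane $\pm m$ has exactly four reduced bases. Their shapes are related by the maps $\tau\mapsto-\bar\tau$ and $b_j\mapsto1-b_j$. These maps preserve the compact set $\F_\alpha$ of shapes at distance at least $\alpha$ from $\partial\F$ with $\Im\tau\le1/\alpha$.

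For a reduced basis write $a=|v_1|$ and $a'=|m|/a$. Then $a\le|v_2|\le2a'/\sqrt3$, and horizontal lattice vectors outside $\Z v_1$ have length at least $a'$.

The second fundamental form of a surface $\Sigma$ is denoted by $\mathcal S$. For $u\in\R^3$, let
\[e_\Sigma(u)=\int_\Sigma|\nabla(u\cdot x)|^2\]
be the energy of the harmonic form $u\cdot dx$ on $\Sigma$.

\subsection{The definable framework}
The word \emph{definable} refers to the structure $\R_{\mathrm{an},\exp}$, generated by the exponential and by restrictions of analytic functions to compact cubes. It is o-minimal \cite{vdDM}. We use the following consequences \cite{vdD}.
\begin{itemize}
\item[(D1)] A definable set has finitely many components. They are definable, relatively open, and connected by piecewise $C^1$ arcs.
\item[(D2)] The parameter space of a definable family of sets has a finite definable partition, over each member of which the family is definably homeomorphic to a product.
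\item[(D3)] Let $n(\sigma,R)$ be a definable function with finitely many values. There is a locally constant function $n^\infty$, on an open set of full measure, such that $n(\sigma,R)=n^\infty(\sigma)$ for large $R$, locally uniformly in $\sigma$.
\end{itemize}

The moduli space of stable curves of genus $g$ is compact. We can therefore fix finitely many Kuranishi families $s\mapsto X_s$, each defined near a closed polydisc, whose open polydiscs contain every stable curve \cite[Chapters XI, XII]{ACG}. We arrange that the singular fibres lie over $\{s_1\cdots s_d=0\}$, and that $X_s$ is the union of \emph{collars}
\[\{z_1z_2=s_i,\ |z_1|,|z_2|\le1\},\qquad i\le d,\quad|s_i|\le\tfrac14,\]
and of a \emph{thick part}. The latter is a compact bordered surface that varies smoothly over the closed polydisc.

Give $X_s$ conformal metrics that vary continuously on the thick part and equal $|dz_1/z_1|$ on the collars. Fix a holomorphic frame $\omega_1,\dots,\omega_g$ of abelian differentials. It is uniformly bounded in these metrics. The hyperbolic metrics also vary continuously on the thick part, so we have the standard fact:
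\begin{itemize}
\item[($*$)] in a smooth $X_s$, the core of an annulus of sufficiently large modulus is either null-homotopic or homotopic to the core of a collar.
\end{itemize}

A \emph{chart} $U$ is obtained from one of the open polydiscs by removing a closed real half-axis from the range of each $s_i$, $i\le d$. The finitely many charts contain every smooth curve. Over $U$ we fix a basis $\gamma_1,\dots,\gamma_{2g}$ of $H_1(X_s,\Z)$. Since the $\arg s_i$ are bounded, each $\gamma_j$ is represented by a bounded number of arcs of bounded length and of radial arcs crossing collars.

Let $s\in U$, and let $\rho$ be an integral $3\times2g$ matrix. There is a harmonic map $x\colon X_s\to T_L$, unique up to translation, whose periods over the $\gamma_j$ are the columns of $L\rho$. We write
\[dx=\Re\varphi,\qquad\varphi=\sum_ic_i\omega_i,\qquad c_i\in\C^3.\]
Let $Z_{U,\rho}$ be the set of $(s,L)$ for which $x$ is a conformal embedding. We then say that $(U,s,\rho)$ \emph{represents} the minimal surface $x(X_s)$ and its translates. Every surface of $\E_g(T_L)$ is represented in this way. The map $Z_{U,\rho}(L)\times T_L\to\E_g(T_L)$, where $Z_{U,\rho}(L)$ is the fibre over $L$, is continuous. It is open because a Kuranishi family is locally universal at each of its points.

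\begin{lemma}\label{lem:definable}
The set $Z_{U,\rho}$ is definable, and so are the functions $\Area$ and $e(u)$ on it.
\end{lemma}
\begin{proof}
Integrating the Laurent expansions in the collars shows that the periods of the $\omega_i$ have the form $h_0(s)+\sum h_i(s)\log s_i$, with the $h_i$ holomorphic near the closed polydisc. They are thus definable on $U$. So are the $c_i$, which solve a linear system, and so are the energies and the area, by the bilinear relations. The conditions that $\varphi\cdot\varphi=0$ and that $\varphi$ have no zero are subanalytic in $(s,c)$. Hence the set where $x$ is a conformal immersion is definable. By (D1), it suffices to show that embeddedness is open and closed in this set.

Openness is clear. Suppose that an immersion $x$ is a limit of embeddings and is not injective. By the maximum principle, two sheets through one point coincide. So $x$ is a multiple cover, and the pairs of distinct points with the same image form a closed surface. The distance between the corresponding sheets of the embeddings, once normalized, converges by Harnack's inequality to a positive solution of $\Delta f+|\mathcal S|^2f=0$ on a component of that surface. Integrating gives $\mathcal S=0$, which is impossible for $g\ge3$.
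\end{proof}

By (D1) and the first variation formula, $\E_g(T)$ is locally connected and the area is constant on its components.

Given $B$, $\eta>0$ and $k\in\{1,\dots,g\}$, let $\E_k(L)$ be the set of $\Sigma\in\E_g(T_L)$ that have a representation with $|\rho|\le B$ and satisfy
\begin{equation}\label{eq:Ek}
\big|\Area(\Sigma)-k|m|\big|<\tfrac12|m|,\qquad e_\Sigma(m)<\eta.
\end{equation}
Let $n_k(L)$ be its number of components. It depends only on $(\sigma,|m|)$.

\begin{proposition}\label{prop:definable}
The function $n_k$ is definable and bounded. Moreover, the number of components of $\E_g(T_L)$ containing a surface represented with $|\rho|\le B$ is bounded in terms of $g$ and $B$.
\end{proposition}
\begin{proof}
Only finitely many pairs $(U,\rho)$ occur, so both bounds follow from (D2).

Points of $Z_{U,\rho}(L)$ and $Z_{U',\rho'}(L)$ represent the same surface exactly when there is a conformal or anticonformal map $f\colon X_s\to X_{s'}$ with $\rho'f_*=\rho$. This relation is definable. Indeed, the isomorphisms between the fibres of two families of stable curves form an analytic space that is finite over the product of the bases \cite[Chapter XII]{ACG}. Its part over $U\times U'$ is definable, and the integral matrix $f_*$ is constant on each of its components. For anticonformal maps, use the conjugate family.

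The components of $\E_k(L)$ are the classes, under this relation, of the components of the subsets of the $Z_{U,\rho}(L)$ cut out by \eqref{eq:Ek}. By (D2), the latter components form finitely many definable families. For each pair of them, the set of $L$ where they are related is definable. Hence $n_k$ is definable.
\end{proof}

\section{Surfaces of large area}
In this section we often omit the index of a sequence.

\begin{definition}\label{def:stack}
Let $L_n$ be reduced. A sequence $\Sigma_n\in\E_g(T_{L_n})$ is \emph{stacked along $m_n=m(L_n)$} if $\Sigma_n$ is cut by at most $2g-2$ curves into $k$ \emph{sheets} and some \emph{necks}, each curve separating a sheet from a neck, so that:
\begin{itemize}
\item[(S1)] each sheet is a graph of slope $o(1)$ over the torus $m^\perp/(\Z v_1+\Z v_2)$ minus disjoint discs of diameter $o(a)$;
\item[(S2)] each neck lifts to a compact connected surface of diameter $o(a)$ and area $o(|m|)$, and one of its tangent planes makes an angle of at least $\pi/4$ with $m^\perp$;
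\item[(S3)] the lifts of the sheets to $\R^3/(\Z v_1+\Z v_2)$ can be indexed by $\Z$ so that $v_3$ raises the index by $k$, and the indices of the sheets adjacent to a lifted neck differ by at most $2g$;
\item[(S4)] the cutting curves bound disjoint annuli in the sheets whose moduli tend to infinity.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:stack}
In a fixed torus $T$, a sequence $\Sigma_n\in\E_g(T)$ with $\Area(\Sigma_n)\to\infty$ has a stacked subsequence.
\end{proposition}
\begin{proof}
\emph{Step 1: the limit.} By Gauss--Bonnet, $\int|\mathcal S|^2=8\pi(g-1)$. We may assume that the measures $|\mathcal S|^2dA$ converge. By the small total curvature estimate \cite{CS}, the curvature is locally bounded off a finite set $P\subset T$. So a subsequence converges to a minimal lamination of $T\setminus P$ \cite[Appendix B]{CM}.

The limit measure of a punctured ball tends to zero with its radius. The same estimate therefore bounds $|\mathcal S|\operatorname{dist}(\cdot,P)$ on the lamination. Under this bound a minimal lamination extends across $P$, by the local removable singularity theorem \cite{MPR}. Its leaves are then complete and have bounded curvature.

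By monotonicity, the area in a small ball is at most a third of the area in the surrounding shell of twice the radius. So the area is unbounded near some point off $P$. There $\Sigma_n$ contains unboundedly many disjoint graphs of a fixed size, and one of them has total curvature $o(1)$. Hence some leaf is flat. We take it as horizontal in this proof.

Lifted to $\R^3$, every other leaf lies in a half-space. A complete minimal surface of bounded curvature in a half-space is a plane \cite{Xav}, so all leaves are horizontal. We can therefore choose $\delta_n\to0$ such that the slope and $|\mathcal S|$ are at most $\delta_n$ outside the balls of radius $\delta_n$ about $P$.

\emph{Step 2: the necks.} The surgery that follows is similar to that of \cite{CKM}. About each point of $P$ fix a cylinder $\overline D_r\times(-2r,2r)$, where $r$ is so small that these are embedded and disjoint. Let $Q$ be a component of the intersection of $\Sigma_n$ with a cylinder.

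If $Q$ has a point at height $\pm r$, it is a nearly horizontal graph over all of $\overline D_r$. So if $Q$ meets the ball of radius $\delta_n$, it is compact and its boundary lies over $\partial D_r$. Its part over $\overline D_r\setminus D_{2\delta_n}$ is then an embedded compact covering of this annulus, hence a union of graphs. Their moduli tend to infinity. The remaining part $Q^\circ$ is connected. By the same argument at height $\pm2\delta_n$, it lies in the ball of radius $3\delta_n$.

Each boundary curve of $Q^\circ$ spans a minimal graph over $\overline D_{2\delta_n}$. It has slope $o(1)$, by linear barriers. If there is only one curve, this graph is $Q^\circ$, by the maximum principle. Otherwise we call $Q^\circ$ a neck, and call the graphs its \emph{caps}. A neck has a vertical tangent plane, since otherwise it would be a covering of the disc. Its area is at most $\frac32\delta_n$ times the length of its boundary, by the first variation formula.

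Replace every neck by its caps. By the maximum principle, the result is a closed embedded surface, and it has slope $o(1)$. Its lift to $\R^3$ is a union of disjoint entire graphs. Each graph has a cocompact stabilizer in $\Lambda$. The stabilizer is primitive, because the translates of a graph are ordered. Disjoint graphs stay at bounded distance from parallel planes. So all stabilizers equal $\Lambda\cap m_n^\perp$ for one primitive $m_n$, whose direction tends to the vertical.

The capped surface thus consists of $k\le g$ parallel tori, and we may assume $k$ constant. Removing the caps gives the sheets. Necks have non-positive Euler characteristic, and each cap removed from a torus contributes $-1$. So there are at most $2g-2$ caps. As $a$ is at least the systole of $T$, we obtain (S1), (S2) and (S4).

Index the lifted tori by height. A lifted neck that joins two of them must meet every torus in between, and it can do so only along a cap in the same ball. This proves (S3).
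\end{proof}

The next proposition is the key estimate. Its constant is uniform even when $\Im\tau\to\infty$.

\begin{proposition}\label{prop:estimates}
There is $B=B(g)$ with the following property. If $\Sigma_n$ is stacked along $m_n$ with $k$ sheets, then $k\le g$ and:
\begin{itemize}
\item[(a)] $\Area(\Sigma_n)=(k+o(1))|m_n|$;
\item[(b)] $e_{\Sigma_n}(m_n)\to0$;
\item[(c)] for large $n$, every representation of $\Sigma_n$, with respect to any reduced basis of $\pm m_n$, has $|\rho|\le B$;
\item[(d)] for large $n$, all $u\in\R^3$ and $j=1,2$, we have $e_{\Sigma_n}(u)\ge\dfrac{|m_n|}{2|v_j|^2}(u\cdot v_j)^2$.
\end{itemize}
\end{proposition}
\begin{proof}
Each sheet has genus one, so $k\le g$. Part (a) follows from (S1) and (S2).

For (d), the closed geodesics of the flat torus parallel to $v_j$ have transverse measure $|m|/|v_j|\ge\sqrt3a/2$. Those that meet a hole have measure $o(a)$. The others lift to closed curves of length $(1+o(1))|v_j|$ on a sheet, over which $u\cdot dx$ has period $u\cdot v_j$. Apply the Cauchy--Schwarz inequality on each curve and integrate.

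For (b), define a function $f$ on the lift of $\Sigma$ to $\R^3/(\Z v_1+\Z v_2)$ as follows. On the sheet of index $j$, outside the annuli of (S4), put $f=j/k$. On a neck, let $f$ be the least value on an adjacent sheet. Interpolate harmonically on the annuli. Then $df$ descends to $\Sigma$ and is cohomologous to $m\cdot dx$. The jumps of $f$ are at most $2g$, so its energy tends to zero. Harmonic forms minimize energy, and (b) follows.

We turn to (c). Below, constants depend only on $g$ and the charts, and $n$ is large. By ($*$), the core of each annulus has bounded intersection number with the $\gamma_j$. So the periods of $df$ over the $\gamma_j$ are bounded. These periods form the third row of $\rho$. The same fact shows that $df$ has zero period over the core of each collar.

\emph{The size of the thick part.} Let $\lambda=\sum|c_i|$, so that $|\varphi|\le C\lambda$. We claim that $\lambda\le Ca$.

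The $\omega_i$ are independent on the thick part of every fibre over the closed polydisc. By compactness, $|\varphi|\ge c\lambda$ somewhere on the thick part, and the derivatives of $\varphi$ are $O(\lambda)$. Hence $\Sigma$ contains an embedded disc $D$ that lifts to a graph of slope at most $1/10$ over a planar disc of radius $c'\lambda$.

Suppose that $c'\lambda\ge10a$. A neck meeting the inner half of $D$ would lie in $D$, by its diameter. This is impossible, since its tangent planes range from nearly horizontal to an angle of $\pi/4$. So the inner half lies in a sheet. Starting from the centre of $D$, follow the sheet over the segment $v_1$. This path has length less than $2a$, so it stays in the inner half. The lift of $D$ thus contains two points differing by $v_1$, although $D$ is embedded in $T_L$. The claim follows. In particular, arcs of bounded length contribute $O(a)$ to the periods.

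\emph{The collars.} In a collar, put $\ell=\log(1/|s_i|)$ and expand
\[\varphi=\big(\varphi_0+\varphi_+(z_1)+\varphi_-(z_2)\big)\frac{dz_1}{z_1},\qquad|\varphi_+|\le Ca|z_1|,\quad|\varphi_-|\le Ca|z_2|.\]
A radial arc contributes $\pm\ell\Re\varphi_0+O(a)$. The constant term of the identity $\varphi\cdot\varphi=0$ gives
\begin{equation}\label{eq:collar}
\varphi_0\cdot\varphi_0=O(a^2e^{-\ell}).
\end{equation}
The core has period $p=-2\pi\Im\varphi_0$, which is a horizontal lattice vector, as noted above. The collar has area at least $\ell|p|^2/4\pi$, so (a) gives $\ell|p|^2\le Caa'$. There are three cases.
\begin{itemize}
\item If $p=0$, then $\varphi_0$ is real, and \eqref{eq:collar} gives $\ell\varphi_0=O(a)$.
\item If $p\notin\Z v_1$, then $|p|\ge a'$. So $\ell\le C$, and again $\ell\varphi_0=O(a)$.
\item If $p\in\Z v_1\setminus\{0\}$, then $\ell\le Ca'/a$, so $\ell\varphi_0=O(a')$. By the imaginary part of \eqref{eq:collar}, the component of $\Re\varphi_0$ along $v_1$ is $O(ae^{-\ell})$.
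\end{itemize}

Consequently the period $n_1v_1+n_2v_2+n_3v_3$ of each $\gamma_j$ has length $O(a')$, and its component along $v_1$ is $O(a)$. Its horizontal part is $(n_1+b_1n_3)v_1+(n_2+b_2n_3)v_2$, and $n_3$ is bounded. The horizontal component orthogonal to $v_1$ bounds $n_2$. The component along $v_1$ then bounds $n_1$.
\end{proof}

From now on we use this $B$ in the definition of $\E_k(L)$. We fix a small $\alpha>0$ and put $\eta=\alpha/(20g)$.

Fix $T$ and $0<\epsilon<\eta$. By the last two propositions, every $\Sigma\in\E_g(T)$ of sufficiently large area has a \emph{type}. By this we mean a pair $(\pm m,k)$ for which (c) and (d) hold, and
\begin{equation}\label{eq:type}
\big|\Area(\Sigma)-k|m|\big|\le\epsilon|m|,\qquad e_\Sigma(m)\le\epsilon.
\end{equation}
Indeed, a sequence of counterexamples would have a stacked subsequence.

\begin{corollary}\label{cor:type}
Let $L'$ be a basis of the lattice of $T$ with shape in $\F_\alpha$ and with $m'=m(L')$ sufficiently long. If $\Sigma\in\E_g(T)$ satisfies \eqref{eq:Ek} for $(m',k)$, even with non-strict inequalities, then $(\pm m',k)$ is its only type. Hence $\E_k(L')$ is the set of surfaces of this type, and it is open and closed in $\E_g(T)$.
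\end{corollary}
\begin{proof}
The area of $\Sigma$ is large, so $\Sigma$ has a type, with plane $\pm m$ and reduced basis $v_1,v_2,v_3$. Suppose that $m'\ne\pm m$. By (d), $\eta\ge\frac{\sqrt3}4(m'\cdot v_1)^2$, so the integer $m'\cdot v_1$ vanishes. Then $m'\cdot v_2\ne0$, and (d) gives $\eta\ge3a^2/(8|m|)$. Since $|m|\le2\Area(\Sigma)\le4g|m'|$, we obtain
\[|v_1|^2\le\tfrac{32}3g\eta|m'|<\alpha|m'|.\]
But $v_1$ is a nonzero vector of $\Lambda\cap m'^\perp$, and these have squared length at least $|m'|/\Im\tau'\ge\alpha|m'|$. So $m'=\pm m$, and the area determines $k$. The strict inequalities and the bound on $\rho$ now follow from \eqref{eq:type} and (c).
\end{proof}

\section{Theta functions and embeddedness}
We use classical facts on theta divisors, for which see \cite[Chapter 11]{BL}.

\begin{proof}[Proof of Theorem~C]
Let $\Sigma\in\E_3(T)$ be oriented. It is a Heegaard surface \cite{Mee}, so it is null-homologous and $H_1(\Sigma,\Z)\to\Lambda$ is onto. The kernel of this map is therefore Lagrangian. Choose a symplectic basis $\mathsf A_j,\mathsf B_j$ such that the $\mathsf A_j$ span the kernel and $\mathsf B_j$ maps to $v_j$. The period matrix $\Omega$ is then determined up to adding an integral symmetric matrix.

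Let $\omega$ be the vector of normalized differentials, and let $\mathfrak u=\int\omega$ be the Abel map. Comparing periods and using the bilinear relations gives
\begin{equation}\label{eq:abel}
x=LY^{-1}\Im\mathfrak u,\qquad e_\Sigma(u)=u^tLY^{-1}L^tu.
\end{equation}
This yields the formula for the area. The map $x$ is conformal exactly when the canonical image lies on the conic with matrix $Y^{-1}L^tLY^{-1}$.

In genus three, the canonical image lies on a conic only if the curve is hyperelliptic, and the conic is then unique. In that case exactly one even theta function $\theta[\varepsilon',\varepsilon'']$ vanishes at $0$, where $\varepsilon',\varepsilon''\in\{0,1\}^3$. Its divisor is
\[\Theta=\{\mathfrak u(p)-\mathfrak u(q):p,q\in\Sigma\},\]
and its Hessian at $0$ is the equation of the conic.

By \eqref{eq:abel}, $x(p)=x(q)$ if and only if $\mathfrak u(p)-\mathfrak u(q)$ lies in the real torus $\R^3/\Z^3$. The Abel map is injective. So $x$ is injective if and only if $\Theta$ meets the real torus only at $0$.

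This forces $\varepsilon'=0$. Otherwise, choose $\delta\in\Z^3$ with $\varepsilon'\cdot\delta$ odd. The characteristic $[\varepsilon',\varepsilon''+\delta]$ is odd, so the nonzero real point $\delta/2$ lies on $\Theta$. Next, $\theta[0,\varepsilon''](z,\Omega)=\theta(z,\Omega+\operatorname{diag}\varepsilon'')$, so we can change the basis to make $\varepsilon''=0$. This fixes $\Omega$ up to even shifts, and (i) and (ii) hold.

Conversely, let $\Omega$ satisfy (i) and (ii). The Hessian has rank three, so the polarized abelian variety is not a product. It is therefore the Jacobian of a smooth curve, which is hyperelliptic because $\theta(0,\Omega)=0$. The map \eqref{eq:abel} is conformal by (ii). It is an immersion because $\omega$ has no zero, and it is injective by (i). By Torelli's theorem the two constructions are inverse to each other. Reversing the orientation conjugates the curve and changes the sign of the $\mathsf A_j$, which gives $-\overline\Omega$.
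\end{proof}

\section{Linearization at the planar limit}
Throughout this section $g=3$. Let $V\colon\R^2\to\C=\R^2$ be the map $V(y)=y_1+\tau y_2$. For $\Omega'$ of degree two, write $\vartheta=\theta(\cdot,\Omega')$ and $Y'=\Im\Omega'$. We first solve the limiting problem
\begin{equation}\label{eq:limit}
\vartheta(0)=0,\qquad\Hess\vartheta(0)=\kappa\,Y'^{-1}V^tVY'^{-1},\qquad\kappa\ne0.
\end{equation}

\begin{lemma}\label{lem:limit}
Up to even shifts, \eqref{eq:limit} has exactly one solution $(\Omega',\kappa)$ with $\frac12\tr(VY'^{-1}V^t)\le3\Im\tau$. This solution is non-degenerate, and $\frac12\tr(VY'^{-1}V^t)=2\Im\tau$. Moreover:
\begin{itemize}
\item[(1)] $\vartheta$ has no zeros in $\R^2\setminus\Z^2$;
\item[(2)] there is a group isomorphism $q\colon\R^2/\Z^2\to E_\tau$ such that, for each $b$, the function $\log|\vartheta(\xi+iY'b)|+2\pi\Gamma_{(\tau,b)}(q(\xi))$ is independent of $\xi\in\R^2$;
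\item[(3)] if $b\notin\Z^2$ and $\vartheta(\xi+iY'b)=0$, then $\nabla\vartheta$ at this point is not a complex multiple of a real vector.
\end{itemize}
\end{lemma}
\begin{proof}
Let $J=\C^2/(\Z^2+\Omega'\Z^2)$. As $\vartheta$ is even, its divisor is singular at $0$. So $J$ is a polarized product $E_0\times E_1$, and the divisor is $E_0\cup E_1$.

Consider the homomorphism $w\colon J\to E_\tau$ given by $w(z)=VY'^{-1}\Im z$. Let $W\colon\C^2\to\C$ be the complex linear extension of $VY'^{-1}$, and put
\[q_0=\frac{W(z)}{2i},\qquad q_1=-\frac{W(\bar z)}{2i},\qquad\text{so that}\quad w=q_0+q_1.\]
The second equation of \eqref{eq:limit} says that the two branches of the divisor at $0$ are $\{q_1=0\}$ and $\{q_0=0\}$. So $w$ is holomorphic on one factor and antiholomorphic on the other, of degrees $d_0>0$ and $-d_1<0$.

The fibres of $w$ are Lagrangian, so $w$ has total degree zero on the divisor, and $d_0=d_1$. Its energy on the divisor is $\frac12\tr(VY'^{-1}V^t)=(d_0+d_1)\Im\tau$. The assumed bound gives $d_0=d_1=1$. Thus $(q_0,q_1)$ identifies $J$ with $E_\tau\times\overline{E_\tau}$, and $w$ with the sum map.

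Conversely, for this product the kernel of the sum map is the antidiagonal. It is Lagrangian and meets the divisor only at $0$. The argument in the proof of Theorem~C then gives a matrix $\Omega'$, unique up to even shifts. This proves existence, uniqueness and (1).

By the heat equation, $\{\Omega':\vartheta(0)=0\}$ is a smooth hypersurface. The moduli of the two factors are local coordinates on it. The remaining three complex equations determine $\kappa$ and require the Hopf differentials of the affine maps $w|_{E_0}$ and $w|_{E_1}$ to vanish. Each of these has a non-degenerate zero as a function of the modulus of its factor. So the solution is non-degenerate.

For $z=\xi+iy$, the functions $\log|\vartheta(z)|-\pi y^tY'^{-1}y$ and $-2\pi\big(G(q_0)+G(q_1)\big)$ descend to $J$ and have the same $dd^c$. Hence they differ by a constant. When $y=Y'b$ we have
\[q_0=\tfrac12Vb+q(\xi),\qquad q_1=\tfrac12Vb-q(\xi),\qquad q(\xi)=W(\xi)/2i.\]
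This gives (2). If $b\notin\Z^2$, then $q_0$ and $q_1$ cannot both vanish in $E_\tau$. A zero of $\vartheta$ is then a smooth point of the divisor, with conormal $W$ or its conjugate. As $W|_{\R^2}$ is an isomorphism onto $\C$, we get (3).
\end{proof}

\begin{proposition}\label{prop:three}
Let $\sigma_0$ be interior to $\F_\alpha$, and suppose that all critical points of $\Gamma_{\sigma_0}$ are non-degenerate. Let $L_n$ be bases of a fixed lattice with $\sigma(L_n)\to\sigma_0$ and $|m_n|\to\infty$. For large $n$, the sets $\E_1(L_n)$ and $\E_3(L_n)$ of \eqref{eq:Ek} are empty, and $\E_2(L_n)$ consists of $\nu(\sigma_0)$ translation classes. Exactly four of these are Meeks surfaces.
\end{proposition}
\begin{proof}
Rotate and rescale so that $v_1=(1,0)$, $v_2=(\tau,0)$ and $v_3=(Vb,h)$ in $\C\times\R$. Then $h\to0$. Write
\begin{gather*}
\Omega=\begin{pmatrix}\Omega'&z\\z^t&\Omega_{33}\end{pmatrix},\qquad z=\xi+iy,\qquad t=e^{\pi i\Omega_{33}},\\
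\beta=Y'^{-1}y,\qquad Y_*=\Im\Omega_{33}-y\cdot\beta.
\end{gather*}
Then
\begin{equation}\label{eq:expansion}
\theta\big((x',x_3),\Omega\big)=\sum_{j\in\Z}t^{j^2}e^{2\pi ijx_3}\vartheta(x'+jz).
\end{equation}
For $\Omega'$ and $z$ in compact sets, the blocks of $H=\Hess\theta(0,\Omega)$ are
\begin{gather*}
H'=\Hess\vartheta(0)+O(t),\\
H_{\cdot3}=4\pi it\big(\nabla\vartheta(z)+O(t^3)\big),\qquad H_{33}=-8\pi^2t\big(\vartheta(z)+O(t^3)\big).
\end{gather*}
Condition (ii) of Theorem~C reads $H=\kappa F^tF$, where
\begin{equation}\label{eq:F}
F=LY^{-1}=\big(VY'^{-1}-F_3\beta^t,\ F_3\big),\qquad F_3=\frac{(V(b-\beta),\,h)}{Y_*}.
\end{equation}
By \eqref{eq:abel}, if $L^tu=(u',u_3)$, then
\begin{equation}\label{eq:energy}
\begin{gathered}
e_\Sigma(u)=u'^tY'^{-1}u'+\frac{(u_3-\beta\cdot u')^2}{Y_*},\\
\Area(\Sigma)=\tfrac12\tr(VY'^{-1}V^t)+\tfrac12Y_*|F_3|^2.
\end{gathered}
\end{equation}

\emph{Step 1: compactness.} Let $\Sigma_n\in\E_k(L_n)$. By Corollary~\ref{cor:type}, applied for every $\epsilon$, the estimates (a), (b) and (d) of Proposition~\ref{prop:estimates} hold along this sequence. By \eqref{eq:energy}, (a) bounds $Y'^{-1}$ from above and (d) bounds it from below. Also (b) gives $Y_*\to\infty$, so $t\to0$.

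Adding a horizontal lattice vector to $v_3$ changes $\beta$ and $b$ by the same integral vector. We use this to make $\beta$ bounded, and we use even shifts to make $\Re\Omega$ bounded. Along a subsequence, $\Omega'$ and $z$ converge. In the limit $\vartheta(0)=0$, so $\Hess\vartheta(0)$ has rank two.

Since $H_{33}\to0$, we have $|F_3|=o(\|F\|)$. By \eqref{eq:F}, $\|F\|$ is then bounded above and away from zero, and hence so is $|\kappa|$. It follows that $|F_3|^2=O(|t|)$ and $Y_*|F_3|\to0$. Thus $b-\beta\to0$, so $\beta$ was already bounded in the original basis, to which we return.

The limit of $(\Omega',\kappa)$ solves \eqref{eq:limit}, with $\frac12\tr(VY'^{-1}V^t)=k\Im\tau$ and $k\le3$. So it is the solution of Lemma~\ref{lem:limit}, and $k=2$.

The last column of $H$ is a complex multiple of a real vector. Dividing by $t$, the same holds in the limit for $(\nabla\vartheta(z),2\pi i\vartheta(z))$. By Lemma~\ref{lem:limit}(3), $\vartheta(z)\ne0$. Therefore $\Re\nabla\log\vartheta(z)=0$. By Lemma~\ref{lem:limit}(2), this says that $q(\xi)$ is a critical point of $\Gamma_{\sigma_0}$.

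Now $|F_3|^2$ is comparable to $|t|$. The horizontal part of $F_3$ is $O(t)$, by \eqref{eq:F} and $H_{\cdot3}=O(t)$. We may therefore write
\[F_3=(\varepsilon^2f,\varepsilon),\qquad t=\varepsilon^2t',\]
where $\varepsilon\to0^+$, the vector $f\in\R^2$ is bounded, and $t'$ is bounded above and away from zero.

\emph{Step 2: the implicit function theorem.} In these variables, the equations $\theta(0,\Omega)=0$ and $H=\kappa F^tF$, together with the definition of $F_3$, become
\begin{align}
\vartheta(0)&=O(\varepsilon^2),\quad\Hess\vartheta(0)=\kappa Y'^{-1}V^tVY'^{-1}+O(\varepsilon^2),\label{e1}\\
V(b-\beta)&=h\varepsilon f,\label{e2}\\
\tfrac1{2\pi i}\nabla\log\vartheta(z)&=Y'^{-1}V^tf-\beta+O(\varepsilon^2),\label{e3}\\
-8\pi^2t'\vartheta(z)&=\kappa+O(\varepsilon^2),\label{e4}\\
h&=\varepsilon\big(\tfrac2\pi\log\tfrac1\varepsilon-\tfrac1\pi\log|t'|-y\cdot\beta\big).\label{e5}
\end{align}
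Each $O(\varepsilon^2)$ is $\varepsilon^2$ times a smooth function of all the variables.

Regard \eqref{e1}--\eqref{e4} as sixteen real equations for $(\Omega',\kappa,y,\xi,f,t')$, with parameters $(\sigma,\varepsilon,h)$. At $(\sigma_0,0,0)$ the system is triangular:
\begin{itemize}
\item \eqref{e1} determines $(\Omega',\kappa)$, by Lemma~\ref{lem:limit};
\item \eqref{e2} determines $y$;
\item the imaginary part of \eqref{e3} says that $q(\xi)$ is critical for $\Gamma_{\sigma_0}$;
\item the real part of \eqref{e3} determines $f$, and \eqref{e4} determines $t'$.
\end{itemize}
Every diagonal block of the linearization is invertible. So each critical point continues to a locally unique solution, smooth in $(\sigma,\varepsilon,h)$.

Substitute this solution in \eqref{e5}. The right side tends to $0$ with $\varepsilon$, and its $\varepsilon$-derivative is $\frac2\pi\log\frac1\varepsilon+O(1)>0$. Hence each small $h>0$ gives exactly one small $\varepsilon>0$. We obtain one matrix $\Omega$, up to even shifts, for each critical point. By Step~1, for large $n$ every surface in question comes from one of them.

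\emph{Step 3: embeddedness.} We verify condition (i) of Theorem~C for these matrices. Let $(x',x_3)\in[-\frac12,\frac12]^3$. If $x'$ stays away from $0$, then $\theta\ne0$ for large $n$, by \eqref{eq:expansion} and Lemma~\ref{lem:limit}(1). For small $x'$, use $\theta(0)=0$, the evenness of $\theta$, \eqref{e1} and \eqref{e4} to get
\[\frac\theta\kappa=\frac{1+o(1)}2\,|VY'^{-1}x'|^2+\frac{1+o(1)}{4\pi^2}\,\varepsilon^2(1-\cos2\pi x_3)+O\big(\varepsilon^2|x'||x_3|\big).\]
Here $o(1)$ refers to $n\to\infty$ and $x'\to0$. The real part is positive unless $(x',x_3)=0$. So each $\Omega$ gives an embedded surface. It lies in $\E_2(L_n)$, by \eqref{eq:energy} and Corollary~\ref{cor:type}.

Finally, $\Omega\mapsto-\overline\Omega$ replaces $\xi$ by $-\xi$. So unoriented translation classes correspond to critical points modulo sign. A surface is a Meeks surface exactly when $-\overline\Omega$ is an even shift of $\Omega$. By uniqueness, this happens exactly when $q(\xi)$ is one of the four half-periods. These are always critical, because $\Gamma_{\sigma_0}$ is even and smooth there.
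\end{proof}

\section{Proof of Theorems A and B}
\begin{proof}[Proof of Theorem~A]
Put $c_0=2\pi/(3\zeta(3))$. The number of planes $\pm m$ with $|m|\le R$ is $c_0R^3+o(R^3)$. By Proposition~\ref{prop:definable} and (D3), each $n_k(\sigma,|m|)$ has a limit $n_k^\infty(\sigma)$ for almost every $\sigma$. Define
\[c(\alpha)=c_0\sum_{k=1}^g\frac1{k^3}\int_{\F_\alpha}n_k^\infty\,d\mu.\]
No torus $T$ enters this definition.

Now fix $T$. For planes with shape in $\F_\alpha$ and $|m|$ large, Corollary~\ref{cor:type} shows that the sets $\E_k(L)$ are pairwise disjoint unions of components of $\E_g(T)$. These components have area $(k+o(1))|m|$.

The functions $n_k$ are bounded. On compact subsets of an open set of full measure they equal the locally constant functions $n_k^\infty$ once $|m|$ is large. Each plane has four reduced bases, so Lemma~\ref{lem:count} gives
\[\sum_{\pm m:\ |m|\le R,\ \sigma\in\F_\alpha}n_k=c_0R^3\int_{\F_\alpha}n_k^\infty\,d\mu+o(R^3).\]
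Taking $R=(1\pm\epsilon)A/k$ and letting $\epsilon\to0$, we find $c(\alpha)A^3+o(A^3)$ such components of area at most $A$.

Consider the other components of area at most $A$. By Lemma~\ref{lem:bounded}, only finitely many have area below a given threshold. Each of the rest contains a surface with a type $(\pm m,k)$, where $|m|\le2A$ and the shape lies outside $\F_\alpha$. By Proposition~\ref{prop:estimates}(c) and Proposition~\ref{prop:definable}, each such plane accounts for at most $C(g)$ components. By Lemma~\ref{lem:count} and the total count of planes, there are $8c_0(1-\mu(\F_\alpha))A^3+o(A^3)$ such planes. Therefore
\[c(\alpha)\le\liminf\frac{N_g(T,A)}{A^3}\le\limsup\frac{N_g(T,A)}{A^3}\le c(\alpha)+C'(g)\big(1-\mu(\F_\alpha)\big).\]
Letting $\alpha\to0$, we see that the limit exists, is finite, and equals $c_g=\lim c(\alpha)$. It does not depend on $T$.

For positivity we use the construction by which Traizet \cite{Tra} obtains every genus in every torus. For each $g\ge3$, it provides a non-empty open set of shapes $(\tau,b)$, those near the periods of a non-degenerate balanced configuration, with the following property. For all sufficiently small $h>0$, the torus with periods $(1,0)$, $(\tau,0)$, $(b_1+b_2\tau,h)$ contains an embedded orientable minimal surface of genus $g$. As $h\to0$, this surface consists of a fixed number $k$ of nearly horizontal tori, with consecutive ones joined by $g-1$ shrinking catenoidal necks in all.

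After changing basis and shrinking the open set, we may assume that it lies in some $\F_\alpha$. Rescaled to volume one, these surfaces are stacked in the sense of Definition~\ref{def:stack}. Proposition~\ref{prop:estimates} allows the torus to vary, so they belong to $\E_k(L)$ for small $h$. Hence $n_k^\infty\ge1$ on a set of positive measure, and $c_g\ge c(\alpha)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Chen, Fu and Lin \cite{CFL} prove the following for $b\notin\Z^2$. The function $\Gamma_\sigma$ has $4$, $6$, $8$ or $10$ critical points. For every $\tau$ and almost every $b$ they are all non-degenerate. For some $\sigma$ there are ten non-degenerate critical points.

Critical points stay away from the poles, so non-degeneracy defines an open set of full measure on which $\nu$ is locally constant. We have $4\le\nu\le7$, and $\nu=7$ on a non-empty open set. This gives the bounds on $\int\nu\,d\mu$.

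By Lemma~\ref{lem:count}, every interior shape is a limit of shapes of bases of a fixed lattice with $|m|\to\infty$. So Proposition~\ref{prop:three} gives $n_2^\infty=\nu$ and $n_1^\infty=n_3^\infty=0$ almost everywhere on $\F_\alpha$. Hence $c_3=\frac18c_0\int\nu\,d\mu$, as claimed.

By compactness, the conclusion of Proposition~\ref{prop:three} holds for all long $m$ whose shape lies in a given compact set of non-degenerate interior shapes. By Lemma~\ref{lem:count}, it therefore holds for a set of planes of density one. Each remaining plane accounts for a bounded number of components, so together they account for $o(A^3)$.
\end{proof}

\section{Remarks on the count}
Theorem~A counts connected components. In genus three, Theorem~B shows that almost all of them are single translation classes. For $g\ge4$ our argument does not decide this, and it does not evaluate $c_g$. We obtain no error term, because (D3) gives no rate.

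The count also shows the global effect of bifurcations like those found in \cite{KPS}. Near the planar limit, the four Meeks surfaces are present for every shape covered by Proposition~\ref{prop:three}. The other surfaces correspond to pairs $\pm q$ of critical points, and their number can change only across shapes where $\Gamma_\sigma$ has a degenerate critical point. The planes of a single lattice sample every shape. So each region in the complement of this degenerate set contributes to every flat torus, in proportion to its measure.

\appendix
\section{Auxiliary results}
\subsection{Surfaces of bounded area}
\begin{lemma}\label{lem:bounded}
The number $N_g(T,A)$ is finite.
\end{lemma}
\begin{proof}
Since $\E_g(T)$ is locally connected, it suffices to prove compactness under an area bound. By \cite{CS,Whi}, a sequence of bounded area and genus subconverges to a closed embedded minimal surface, smoothly away from finitely many points. If the multiplicity is one, the convergence is smooth everywhere. Otherwise the limit, or its two-sided cover, is stable. It is then flat, as the test function $1$ shows.

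In the second case the surfaces lie in a thin neighbourhood of a flat $2$-torus, where the height is single-valued. The height is harmonic, hence constant, which contradicts $g\ge3$.
\end{proof}

\subsection{Equidistribution of shapes}
The following lemma is of a known kind; compare Schmidt \cite{Sch} and Marklof \cite{Mar}. We include a proof that covers every lattice.

\begin{lemma}\label{lem:count}
Let $\Lambda$ have covolume one, and let $D\subset\F$ be bounded, with boundary of measure zero. The number of bases $L\in\mathrm{SL}_3(\R)$ of $\Lambda$ with $\sigma(L)\in D$ and $|m(L)|\le R$ is
\[\frac{8\pi}{3\zeta(3)}\,\mu(D)R^3+o(R^3).\]
\end{lemma}
\begin{proof}
We may assume that $\mu(D)>0$. Let
\[\mathcal B_R=\{L\in\mathrm{SL}_3(\R):\sigma(L)\in D,\ 1\le|m(L)|\le R\}.\]
Haar measure is a multiple of the product of Haar measure on $\mathrm{SO}(3)$, of $\mu$, and of $|m|^2\,d|m|$. By Siegel's mean value formula, a random lattice has on average $4\pi R^3/(3\zeta(3))$ primitive dual vectors of length at most $R$. Each of them generically has two reduced bases. So when $\mathrm{SL}_3(\Z)$ has covolume one, $\mathcal B_R$ has volume $\frac{8\pi}{3\zeta(3)}\mu(D)(R^3-1)$.

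On $\mathcal B_R$, the horizontal parts of the columns are $O(|m|^{1/2})$, and the only vertical part is $1/|m|$. Hence multiplying $L$ on either side by a matrix $\epsilon$-close to the identity changes $\sigma$ and $\log|m|$ by $O(\epsilon)$, uniformly in $R$. Thus the sets $\mathcal B_R$ are well rounded: thickening or shrinking them in this way changes their volume by a factor that tends to $1$ with $\epsilon$, uniformly for large $R$.

The same holds for their left translates by a fixed matrix. For a well-rounded family with volume tending to infinity, the number of points of $\mathrm{SL}_3(\Z)$ is asymptotic to the volume \cite{EM,GN}. The positively oriented bases of $\Lambda$ form one coset of $\mathrm{SL}_3(\Z)$, and the lemma follows.
\end{proof}

\end{document}
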